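# Instance-optimal error bounds for approximate eigenvalues and singular values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sharp error bounds for Ritz values involve a gap to the uncomputed part of the spectrum, and this gap is usually assumed rather than verified. We determine what can be certified about the eigenvalues of an $n\times n$ Hermitian matrix from $t$ matrix-vector products when nothing is assumed. The answer holds for every spectrum, not only in the worst case. The Lanczos process with a random start gives an explicit set that contains each eigenvalue with probability at least $1-\delta$. We prove that for $\delta\ll 1/n$, this set after $2t$ steps is essentially contained in the set returned by any algorithm that has the same guarantee and uses $t$ products. The competing algorithm may be adaptive, randomized, and designed for the given spectrum. The factor 2 is sharp. For all $\delta\le 1/8$ a factor $O(1+\log t/\log(1/\delta))$ suffices, in any dimension. We deduce optimal bounds for the leading Ritz value and for the gap, treat multiplicities, and extend the results to singular values. The proofs rest on an exact identity: on randomly rotated matrices, the expected output of any such algorithm is a polynomial of degree at most $2t$ in a deleted eigenvalue.

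## 1. Introduction

Large eigenvalue and singular value problems are commonly solved by methods that access the matrix only through products with vectors. Such a method builds a subspace, extracts Ritz pairs $(\theta_i,\widehat x_i)$, and stops when an error bound is small enough. Completing the $k$ Ritz vectors to a unitary matrix brings a Hermitian matrix $A$ to the form

$$
\begin{bmatrix}\widehat\Lambda&E^*\\ E&A_2\end{bmatrix},\qquad \widehat\Lambda=\operatorname{diag}(\theta_1,\dots,\theta_k),\quad E=[E_1,\dots,E_k]. \tag{1.1}
$$

Haas and Nakatsukasa [9] proved the asymptotically sharp bound

$$
|\theta_i-\lambda_i|\le c\,\frac{\|E_i\|_2^2}{\mathrm{Gap}_i},\qquad \mathrm{Gap}_i=\min_j|\theta_i-\lambda_j(A_2)|, \tag{1.2}
$$

where $c\to1$ as $E\to0$. The residual norm $\|E_i\|_2$ is known, but $\mathrm{Gap}_i$ is not. If the subspace has missed an eigenvalue, a gap estimated from the Ritz values can be wrong, and so can the resulting bound.

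This leaves two questions. Which error bounds can be guaranteed when nothing is assumed about $A_2$? Could a different subspace, extraction or use of randomness guarantee more at the same cost? We answer both, for each spectrum separately.

**Notation.** The eigenvalues of $A$ are $\lambda_1\ge\dots\ge\lambda_n$, and $\lambda(A)$ is the set they form. Ritz values and singular values $\sigma_i$ are also in decreasing order. Matrices are complex, except in Section 3.4, and polynomials are real. The letter $U$ denotes a Haar-distributed unitary matrix. Arithmetic is exact, and cost means the number of matrix-vector products.

**Algorithms and the information available to them.** An *algorithm with $t$ products*, $t\ge1$, chooses vectors $v_1,\dots,v_t$ and receives $y_s=Bv_s$, where $B$ is its input. Each $v_s$ is a Borel function of $y_1,\dots,y_{s-1}$ and a random seed. The output is a Borel function of the seed and all the answers. Block, restarted and sketched methods are all of this form.

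An error bound is a statement about where the eigenvalues lie. We therefore let the algorithm return a set $\mathcal T\subset\mathbb R$, and say that it has *level $\delta$* if

$$
\mathbb P(\lambda\notin\mathcal T)\le\delta\quad\text{for every Hermitian }B\in\mathbb C^{n\times n}\text{ and every }\lambda\in\lambda(B).
$$

The algorithm must be reliable on all inputs, but it need only be efficient on the one that interests us. We assess it on $UAU^*$. Thus it may know the eigenvalues of $A$ in advance, but not the eigenvectors. Some such restriction is needed, since an algorithm that knows $A$ entirely can test $B=A$ with one random product. For a unitarily invariant method the rotation makes no difference.

**The Lanczos enclosure.** Running $m$ Lanczos steps from a unit vector $q$ costs $m$ products and determines the Christoffel function

$$
\chi_m(z)=\min\{\|p(A)q\|_2^2:\ \deg p\le m,\ p(z)=1\}.
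$$

Suppose that there is no breakdown. Let $p_0,\dots,p_m$ be the orthonormal Lanczos polynomials and $\beta_1,\dots,\beta_m$ the off-diagonal coefficients. Then

$$
\frac1{\chi_m(z)}=\sum_{j=0}^m p_j(z)^2=\frac{\prod_{i=1}^m(z-\theta_i)^2}{(\beta_1\cdots\beta_m)^2}\Big(1+\sum_{i=1}^m\frac{\|E_i\|_2^2}{(z-\theta_i)^2}\Big). \tag{1.3}
$$

The first equality is classical [8]. The second follows from $(zI-T_m)[p_0,\dots,p_{m-1}]^T=\beta_mp_m(z)e_m$, where $T_m$ is the Lanczos matrix. After a breakdown, $\chi_m$ vanishes except at the Ritz values. For $0<\delta<1$ define

$$
\mathcal S_m=\{z\in\mathbb R:\ \chi_m(z)\ge\delta/n\}. \tag{1.4}
$$

This is a nonempty union of at most $m$ compact intervals.

If $Au=\lambda u$ and $\|u\|_2=1$, then $\chi_m(\lambda)\ge|u^*q|^2$. For $q$ uniform on the unit sphere,

$$
\mathbb P(|u^*q|^2<\eta)=1-(1-\eta)^{n-1}\le n\eta. \tag{1.5}
$$

Hence $\mathcal S_m$ has level $\delta$, even if $m$ is chosen during the run.

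**Literature review.** The quadratic residual bounds of Mathias [15], Li and Li [13] and Haas and Nakatsukasa [9], like the classical ones in [18], take spectral information as given. Kuczyński and Woźniakowski [12] showed how a random start can replace such information. Van Dorsselaer, Hochstenbach and van der Vorst [20] derived a posteriori probabilistic bounds from the Lanczos polynomials, and Hochstenbach [10] did so for singular values. The set (1.4) is a variant of their construction. What is new here is its optimality.

Krylov methods have long been known to be worst-case optimal among deterministic algorithms [17]. For adaptive randomized algorithms, lower bounds have been obtained from spiked Wigner matrices [19], from Wishart matrices [4], and by reduction to block Krylov methods [5, 2]. The closest work we know is by Dereziński, Epperly and Meyer [6]. They bound the cost of estimating spectral sums from below by a polynomial degree, for eigenvalues in an arbitrary bounded set. Their hard matrices have specially chosen multiplicities and dimension at least of order $t^6$.

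These results exhibit hard matrices. They do not cover a prescribed spectrum, on which Lanczos often converges much faster than its worst-case rate. We seek *instance optimality*, in a sense analogous to that of [1].

**Key contributions.** Theorem 1 shows that every level-$\delta$ algorithm with $t$ products satisfies

$$
\mathbb P(z\in\mathcal T)\ge1-\sqrt{n\delta}\qquad\text{for all }z\in\mathcal S_{2t}.
$$

When $\delta\ll1/n$, a point that Lanczos cannot rule out in $2t$ steps therefore cannot be ruled out by any method in $t$ products. This holds for every Hermitian matrix, and for interior as well as extremal eigenvalues. The number $2t$ cannot be replaced by $2t-1$. It follows that the gap in (1.2) can be certified at optimal cost, up to the same factor 2.

Theorem 2 removes the relation between $\delta$ and $n$. It needs only $16t$ steps if $\delta\le1/(33t)$, and $O(t\log 2t)$ steps if $\delta=1/8$. Theorem 3 certifies multiplicities, and hence the error in each ordered Ritz value. For well separated eigenvalues it uses $4t$ products, however many eigenvalues are sought.

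Section 2 proves the identity on which these results depend. Section 3 treats eigenvalues and Section 4 singular values. Section 5 gives two examples, and Section 6 states what remains open.

## 2. Basic approach

Consider an algorithm with $t$ products whose output is a number in $[0,1]$. For a list $\Gamma$ of $n$ real numbers, let $F(\Gamma)$ be its expected output on $U\operatorname{diag}(\Gamma)U^*$. In general $F$ is a complicated function of the eigenvalues that are present. It is, however, a simple function of an eigenvalue that has been left out.

**Lemma 1.** *Let $x_0,\dots,x_n$ be real numbers, not necessarily distinct, and let $\Gamma_j$ be this list with $x_j$ deleted. There is a polynomial $P$ of degree at most $2t$ such that*

$$
F(\Gamma_j)=P(x_j),\qquad j=0,\dots,n.
$$

The statement is in the spirit of the polynomial method for quantum queries [3]. For $t=1$ it amounts to a linear relation between simplex splines; see [16].

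We use standard facts about Schur polynomials [14, 11]. Write $s_\kappa(Y)$ for the Schur polynomial of the eigenvalues of $Y$, where $\kappa$ is a partition with at most $n$ parts. Then

$$
(\operatorname{tr}Y)^a=\sum_{|\kappa|=a}f^\kappa s_\kappa(Y),\qquad
\mathbb E\,s_\kappa(XUYU^*)=\frac{s_\kappa(X)s_\kappa(Y)}{s_\kappa(I_n)}, \tag{2.1}
$$

where $f^\kappa$ is the number of standard tableaux of shape $\kappa$. If $\kappa$ has $r$ parts, then $s_\kappa(X)=0$ whenever $\operatorname{rank}X<r$. Moreover $s_\kappa=\det[h_{\kappa_i-i+l}]_{i,l=1}^r$, where the $h_i$ are the complete homogeneous symmetric polynomials (the Jacobi–Trudi formula).

*Proof of Lemma 1.* Let $c\in\mathbb R^{n+1}$ satisfy $\sum_jc_jx_j^i=0$ for $0\le i\le2t$. It suffices to prove $\sum_jc_jF(\Gamma_j)=0$ for every such $c$. Let $\pi_j$ be the distribution of $U\operatorname{diag}(\Gamma_j)U^*$, and put $\pi=\sum_jc_j\pi_j$. This is a finite signed measure with compact support.

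*Step 1: fixed vectors.* Let $X$ be Hermitian of rank at most $2t$. By (2.1),

$$
\int(\operatorname{tr}XB)^a\,d\pi_j(B)=\sum_{|\kappa|=a}\frac{f^\kappa s_\kappa(X)}{s_\kappa(I_n)}\,s_\kappa(\Gamma_j),
$$

and only partitions with at most $2t$ parts contribute. Let $h_i$ refer to the full list $x_0,\dots,x_n$. The generating function $\prod_l(1-x_l\zeta)^{-1}$ shows that

$$
h_i(\Gamma_j)=h_i-x_jh_{i-1}.
$$

So each contributing $s_\kappa(\Gamma_j)$ is a determinant of order at most $2t$ whose entries are affine in $x_j$. It is thus the value at $x_j$ of a fixed polynomial of degree at most $2t$. Hence $\int(\operatorname{tr}XB)^ad\pi=0$ for all $a\ge0$, and $\int e^{\mathrm i\operatorname{tr}XB}d\pi=0$.

Now fix $V\in\mathbb C^{n\times t}$. Every real-linear functional of $BV$ has the form $\operatorname{Re}\operatorname{tr}(Z^*BV)=\operatorname{tr}XB$, where $X=(VZ^*+ZV^*)/2$ has rank at most $2t$. The image of $\pi$ under $B\mapsto BV$ therefore has zero Fourier transform. Consequently

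$$
\int\phi(BV)\,d\pi(B)=0\quad\text{for every }V\text{ and every bounded Borel }\phi. \tag{2.2}
$$

*Step 2: continuous adaptive algorithms.* Fix the random seed, and assume for now that the maps $v_s(y_1,\dots,y_{s-1})$ and the output map $f(y_1,\dots,y_t)$ are continuous. Add independent Gaussian noise of variance $\gamma$ and density $\varphi_\gamma$ to each answer. Given $B$, the noisy answers have joint density

$$
\prod_{s=1}^t\varphi_\gamma\big(y_s-Bv_s(y_1,\dots,y_{s-1})\big).
$$

For fixed $y$, this is a bounded function of $BV$ with a fixed $V$. Its integral against $\pi$ vanishes by (2.2). By Fubini's theorem, the expected noisy output also has integral zero. Let $\gamma\to0$. Continuity and dominated convergence show that the noiseless output has integral zero.

*Step 3: general algorithms.* Let $\varepsilon>0$. Give each sequence $(y_1,\dots,y_s)$ of noiseless answers the measure induced by $|\pi|$. By the theorems of Lusin and Tietze, each $v_s$ agrees with a continuous map outside a set of measure $\varepsilon$. The same holds for $f$, with values kept in $[0,1]$. The modified algorithm has the same run as the original one, except for $B$ in a set of $|\pi|$-measure at most $(t+1)\varepsilon$. By Step 2, the integral of the original output is at most $(t+1)\varepsilon$ in modulus, so it is zero. Averaging over the seed completes the proof. ∎

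We apply the lemma as follows. Take a level-$\delta$ algorithm and a point $z$, and output 1 if $z\notin\mathcal T$ and 0 otherwise. Use the list $z,\lambda_1,\dots,\lambda_n$. Deleting $z$ leaves the eigenvalues of $A$. Deleting any $\lambda_j$ leaves a list containing $z$, for which the output 1 is an error. Thus there is a polynomial $P=P_z$ with

$$
\deg P\le2t,\qquad P(z)=\mathbb P(z\notin\mathcal T),\qquad 0\le P(\lambda_j)\le\delta\quad(1\le j\le n), \tag{2.3}
$$

where $\mathcal T$ is the set returned on $UAU^*$. Any algorithm that rules out $z$ therefore implies the existence of a polynomial filter that does so.

## 3. Error bounds for Ritz values

### 3.1. Enclosing the spectrum

Our main result follows.

**Theorem 1.** *Let $A\in\mathbb C^{n\times n}$ be Hermitian, and let $\chi_{2t}$ and $\mathcal S_{2t}$ be formed from $A$ and any unit vector $q$. Let $\mathcal T$ be the set returned on $UAU^*$ by a level-$\delta$ algorithm with $t$ products. Then, for every real $z$,*

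$$
\mathbb P(z\notin\mathcal T)\,\sqrt{\chi_{2t}(z)}\le\delta. \tag{3.1}
$$

*In particular, every $z\in\mathcal S_{2t}$ belongs to $\mathcal T$ with probability at least $1-\sqrt{n\delta}$.*

*Proof.* Take $P$ from (2.3), and assume $P(z)>0$. Then $P/P(z)$ is admissible in the definition of $\chi_{2t}(z)$, so

$$
\chi_{2t}(z)\le\|P(A)q\|_2^2/P(z)^2\le\delta^2/P(z)^2 .
$$

This is (3.1). The last claim follows from $\chi_{2t}(z)\ge\delta/n$. ∎

For instance, if $n=10^6$ and $\delta=10^{-12}$, the competitor rules out a given point of $\mathcal S_{2t}$ with probability at most $10^{-3}$. By (1.3), the lower bound (3.1) can be evaluated from a single Lanczos run.

One may prefer to require that *all* eigenvalues be covered with probability $1-\delta$. Lanczos then uses the threshold $\delta/n^2$, and $\sqrt{n\delta}$ becomes $n\sqrt\delta$.

Next we compare error bounds for the leading Ritz value.

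**Corollary 1.** *Suppose that an algorithm with $t$ products returns a number $\widehat\mu$, and that $\mathbb P(\widehat\mu<\lambda_1(B))\le\delta$ for every Hermitian input $B$. Run it on $UAU^*$. Independently, run $2t$ Lanczos steps from a uniformly random $q$, and put $\mu=\max\mathcal S_{2t}$. With probability at least $1-2\sqrt{n\delta}$,*

$$
\theta_1\le\lambda_1\le\mu\le\widehat\mu\qquad\text{and}\qquad\mu-\theta_1\le4(\widehat\mu-\lambda_1).
$$

So the certified error $\mu-\theta_1$ is at most four times the length of any correct interval for $\lambda_1$ with right endpoint $\widehat\mu$.

*Proof.* Put $m=2t$ and $\eta=\delta/n$, and let $u_1$ be a unit eigenvector for $\lambda_1$. By (1.5), $|u_1^*q|^2\ge\sqrt\eta$ with probability at least $1-\sqrt{n\delta}$. Fix such a $q$. Then $\chi_m(\lambda_1)\ge\sqrt\eta$, so $\mu\ge\lambda_1$. Theorem 1, with $\mathcal T=(-\infty,\widehat\mu]$ and $z=\mu$, gives $\mu\le\widehat\mu$ with probability at least $1-\sqrt{n\delta}$.

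It remains to prove $\mu-\theta_1\le4(\mu-\lambda_1)$. After a breakdown, $\theta_1=\lambda_1=\mu$. Otherwise $\chi_m(\mu)=\eta$, and we consider

$$
K(x)=\sum_{j=0}^mp_j(x)p_j(\mu).
$$

Let $\nu$ be the spectral measure of $A$ and $q$. By the reproducing property, $K$ is orthogonal to all polynomials of degree below $m$ for the nonnegative measure $(\mu-x)\,d\nu(x)$. This measure has at least $m$ support points, so the zeros of $K$ are real.

By interlacing, every $p_j$ is nonnegative on $[\theta_1,\infty)$. Since $p_0=1$, we have $K\ge1$ there, and $\log K$ is concave there. Also $K(\mu)=1/\eta$, and the Cauchy–Schwarz inequality gives

$$
K(\lambda_1)\le(\chi_m(\lambda_1)\chi_m(\mu))^{-1/2}\le\eta^{-3/4}.
$$

Concavity now yields $\lambda_1-\theta_1\le\frac34(\mu-\theta_1)$, as required. ∎

We can also remove the assumption in (1.2). Let the Ritz pairs in (1.1) come from any method. Run $2t$ Lanczos steps on $A_2$ from a new random vector, and form (1.4) for $A_2$. Each step costs one product with $A$. Let $\widehat{\mathrm{Gap}}_i$ be the distance from $\theta_i$ to the resulting set.

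**Corollary 2.** *We have $\widehat{\mathrm{Gap}}_i\le\mathrm{Gap}_i$ with probability at least $1-\delta$. Suppose that another algorithm is given the Ritz pairs and $E$, makes $t$ further products, and returns a number that exceeds $\mathrm{Gap}_i$ with probability at most $\delta$, whatever $A_2$ is. When $A_2$ is replaced by $UA_2U^*$, this number exceeds $\widehat{\mathrm{Gap}}_i$ with probability at most $\sqrt{n\delta}$.*

*Proof.* For the first claim, apply (1.5) to an eigenvalue of $A_2$ nearest to $\theta_i$. For the second, each product with (1.1) can be computed from one product with $A_2$. If the returned number is $g$, then $\{x:|x-\theta_i|\ge g\}$ is a level-$\delta$ set for $A_2$. Apply Theorem 1 to a point of $\mathcal S_{2t}$ nearest to $\theta_i$. ∎

The replacement of $A_2$ changes none of the quantities on the right of (1.2).

### 3.2. Arbitrary confidence levels

Theorem 1 gives no information when $\delta\ge1/n$. The next result covers that range.

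**Theorem 2.** *Let $0<\delta\le1/8$. Suppose that a level-$\delta$ algorithm with $t$ products rules out $z$ with probability at least $1/2$ on $UAU^*$. Put*

$$
s=4+\Big\lceil\frac{4\log(33t)}{\log(1/\delta)}\Big\rceil .
$$

*Then the Lanczos process with a uniformly random start satisfies $\mathbb P(z\in\mathcal S_{2st})\le\delta$.*

Taking powers of the polynomial in (2.3) would lose a factor $\log n$. To avoid this, we show that the polynomial is nearly constant on all but a few eigenvalues.

We first show that a large multiplicity is hard to count. The argument is of the hidden random matrix type used in [4, 6].

**Lemma 2.** *Let $M>t$. Let $\Gamma$ consist of a list $\Gamma'$, $M$ copies of $x$ and $M-1$ copies of $y$. Let $\widetilde\Gamma$ consist of $\Gamma'$, $M-1$ copies of $x$ and $M$ copies of $y$. Then*

$$
|F(\Gamma)-F(\widetilde\Gamma)|\le\sqrt{\frac{t}{2(M-t)}} .
$$

*Proof.* Write the input as $U\big(\operatorname{diag}(\Gamma')\oplus(x\Pi+y(I-\Pi))\big)U^*$. Here $\Pi$ is an independent, uniformly random orthogonal projector on $\mathbb C^{2M-1}$, of rank $r=M$ or $r=M-1$. Reveal $U$ to the algorithm. It then suffices to consider $t$ products with $\Pi$.

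Before the $i$th product, let $Y$ be the span of the vectors $\Pi v_l$ and $(I-\Pi)v_l$ with $l<i$. This subspace is invariant and $\Pi$ is known on it. We may therefore take $v_i$ to be a unit vector in $Y^\perp$.

Assume inductively that, given the past, $\Pi$ restricted to $Y^\perp$ is uniformly random with rank $r-i+1$ and nullity $2M-r-i$. Then

$$
\Pi v_i=\gamma_iv_i+\sqrt{\gamma_i(1-\gamma_i)}\,w_i,\qquad \gamma_i\sim\mathrm{Beta}(r-i+1,\,2M-r-i),
$$

where $w_i$ is independent of $\gamma_i$ and uniform on the unit sphere of $Y^\perp\cap v_i^\perp$. Given this answer, the distribution of $\Pi$ on the remaining orthogonal complement is still unitarily invariant. Its rank and nullity have each dropped by one, which continues the induction.

Thus $r$ affects the run only through the independent variables $\gamma_i$. The Kullback–Leibler divergence between $\mathrm{Beta}(a+1,a)$ and $\mathrm{Beta}(a,a+1)$ is $1/a$. The total divergence is therefore at most $t/(M-t)$, and Pinsker's inequality gives the claim. ∎

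**Lemma 3.** *In Lemma 1, let $a$ be a median of $P(x_1),\dots,P(x_n)$, and let $0<\tau\le1$. At most $1550\,t^4\tau^{-5}$ indices $j\ge1$ satisfy $|P(x_j)-a|\ge\tau$.*

*Proof.* Let $I_+,I_-\subset\{1,\dots,n\}$ have $N$ elements each, with $P(x_i)\ge P(x_j)+\tau$ for all $i\in I_+$ and $j\in I_-$. Since $a$ is a median, it suffices to prove $N\le775\,t^4\tau^{-5}$. We do so by merging nearby eigenvalues and then applying Lemma 2.

Let $S$ be the set of values $x_1,\dots,x_n$. Choose $\min(|S|,2t+1)$ nodes $r_l\in S$ that maximize the modulus of their Vandermonde determinant. Their Lagrange polynomials $L_l$ then satisfy $|L_l|\le1$ on $S$. For $x,x'\in S$ put

$$
\rho(x,x')=\tfrac12\sum_l|L_l(x)-L_l(x')| .
$$

A nonconstant $L_l$ takes each value in $[-1,1]$ at most $2t$ times. Hence the variation of each $L_l$ along the ordered set $S$ is at most $4t$. The sum of $\rho$ over consecutive points of $S$ is therefore at most $2t(2t+1)\le6t^2$.

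Let $\Gamma'$ be a list of length $n-1$ that contains all the nodes, and let $x,x'\in S$. Apply Lemma 1 to the list $(\Gamma',x,x')$. The resulting polynomial $R$ takes values in $[0,1]$ at the nodes. Since $\sum_lL_l=1$,

$$
|F(\Gamma',x')-F(\Gamma',x)|=\Big|\sum_l\big(R(r_l)-\tfrac12\big)\big(L_l(x)-L_l(x')\big)\Big|\le\rho(x,x'). \tag{3.2}
$$

Put $M=\lceil3t/\tau^2\rceil\le4t/\tau^2$ and $g=\lfloor(N-2t-1)/M\rfloor$, and suppose that $g\ge1$. Reserve one index in $\{1,\dots,n\}$ for each node. Sort the unreserved indices of $I_+$ by the value of $x_i$, and form $g$ consecutive groups of size $M$. One group has $\rho$-diameter at most $6t^2/g$. Choose an index $i$ in it. In the same way, choose a group in $I_-$ and an index $j$ in that group.

In both $\Gamma_i$ and $\Gamma_j$, move the members of the first group to $x_i$ and those of the second to $x_j$, one at a time. There are fewer than $4M$ moves in all, and the reserved entries stay in place. By (3.2), each move changes $F$ by at most $6t^2/g$.

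The two resulting lists are as in Lemma 2, with $M-t\ge2t/\tau^2$. Therefore

$$
\tau\le F(\Gamma_i)-F(\Gamma_j)\le\frac{24Mt^2}{g}+\frac\tau2 .
$$

This gives $g\le192\,t^3\tau^{-3}$, which also holds if $g<1$. Hence $N\le2t+M(g+1)\le775\,t^4\tau^{-5}$. ∎

*Proof of Theorem 2.* Take $P$ from (2.3), and let $a$ be a median of the $P(\lambda_j)$. Then $|P(\lambda_j)-a|\le\delta$ and $P(z)-a\ge3/8$. Since $s\ge5$, Lemma 3 gives

$$
\sum_{j=1}^n|P(\lambda_j)-a|^{2s}\le\int_0^\delta2s\,\tau^{2s-1}\cdot1550\,t^4\tau^{-5}\,d\tau\le3100\,t^4\delta^{2s-5}.
$$

The polynomial $p=\big((P-a)/(P(z)-a)\big)^s$ has degree at most $2st$ and satisfies $p(z)=1$. Also $\mathbb E\|p(A)q\|_2^2=n^{-1}\sum_jp(\lambda_j)^2$. By Markov's inequality and $(8\delta/3)^2\le\delta$,

$$
\mathbb P\big(\chi_{2st}(z)\ge\delta/n\big)\le3100\,(8/3)^6\,t^4\,(8\delta/3)^{2s-6}\le(33t)^4\delta^{s-3}\le\delta .\qquad∎
$$

### 3.3. Error bounds for separated and clustered Ritz values

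To bound $|\theta_i-\lambda_i|$ for $i>1$ we must count eigenvalues as well as enclose them. A single starting vector cannot detect multiplicities, so we use a block.

Let $G\in\mathbb C^{n\times b}$, with $b\le n$, have independent complex Gaussian entries of mean 0 and variance 1. After $m$ block Lanczos steps, which cost $mb$ products, we know $G,AG,\dots,A^mG$. Put $\eta=\delta/(nb)$. For an interval $J=[c-h,c+h]$ and an integer $0\le r<b$, we use two rules.

* **(Lower count.)** If $\|(A-cI)x\|_2\le h\|x\|_2$ on an $r$-dimensional subspace of $\operatorname{range}[G,\dots,A^{m-1}G]$, then $J$ contains at least $r$ eigenvalues.
* **(Upper count.)** If a polynomial $p$ of degree at most $m$ satisfies $p\ge1$ on $J$ and $\sigma_{r+1}(p(A)G)^2<\eta$, then $J$ contains at most $r$ eigenvalues.

Neither rule requires further products. The first is always correct, by the min-max principle for $(A-cI)^2$. The same argument for the projected matrix shows that $J$ then contains at least $r$ Ritz values.

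For the second rule, fix an ordered orthonormal eigenbasis of $A$. Edelman [7] showed that a $b\times b$ matrix with entries distributed as those of $G$ satisfies $\mathbb P(\sigma_b^2<\eta)=1-e^{-b\eta}$. A union bound shows that, with probability at least $1-\delta$,

$$
\sigma_r(X^*G)^2\ge\eta\quad\text{whenever }X\text{ consists of }r\le b\text{ consecutive eigenvectors}. \tag{3.3}
$$

Suppose that (3.3) holds and $J$ contains $r+1$ eigenvalues. Projecting $p(A)G$ onto $r+1$ consecutive eigenvectors with eigenvalues in $J$ gives $\sigma_{r+1}(p(A)G)^2\ge\eta$. Thus all applications of the second rule are correct simultaneously.

Given $\epsilon>0$, call a connected component of $\bigcup_j[\lambda_j-\epsilon,\lambda_j+\epsilon]$ a *cluster interval*.

**Theorem 3.** *Let $W$ be an interval, possibly unbounded, that contains every cluster interval it meets. Suppose that each cluster interval in $W$ contains at most $\ell\ge1$ eigenvalues, counted with multiplicity. Put $b=\ell+1\le n$, and let $\delta\le10^{-3}n^{-2}b^{-5}$.*

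*Suppose that some level-$\delta$ algorithm with $t$ products has the following property on $UAU^*$: with probability at least $1/2$, every point of $\mathcal T\cap W$ is at distance less than $\epsilon$ from $\lambda(A)$.*

*Then, with probability at least $0.89$, the two rules with $m=2t$ certify the exact number of eigenvalues in each cluster interval in $W$, and certify that $W$ contains no others.*

If $W$ is a right half-line, the lower counts and $\theta_i\le\lambda_i$ place $\theta_i$ in the same cluster interval as $\lambda_i$. We then have the certified bound $|\theta_i-\lambda_i|\le2\ell\epsilon$ for every $\lambda_i\in W$. The cost is $2(\ell+1)t$ products, which is $4t$ for well separated eigenvalues. The competitor is not required to count at all.

The proof uses a fact from Chebyshev approximation.

**Lemma 4.** *Let $S\subset\mathbb R$ be finite, let $\omega>0$ on $S$, let $\xi>0$, and let $J$ be a compact interval disjoint from $S$. Call $p$ feasible if $\deg p\le d$ and $\omega|p|\le\xi$ on $S$. If at each endpoint of $J$ some feasible polynomial equals 1, then a single feasible polynomial satisfies $p\ge1$ on $J$.*

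*Proof.* If $|S|\le d$, take a suitable multiple of $\prod_{s\in S}(x-s)$. Otherwise let $a$ be an endpoint of $J$, and let $p$ maximize $p(a)$ among feasible polynomials.

The dual linear program represents evaluation at $a$ by evaluations on $S$. It has an optimal solution supported on at most $d+1$ points $s_i$. It needs $d+1$ points, since otherwise a polynomial of degree at most $d$ would vanish on them but not at $a$. Its coefficients are thus the Lagrange values $L_i(a)$, and complementary slackness gives $\omega(s_i)p(s_i)=\xi\operatorname{sign}L_i(a)$.

No $L_i$ changes sign on $J$, so

$$
p(x)=\xi\sum_i|L_i(x)|/\omega(s_i)>0\qquad(x\in J).
$$

Hence $p$ dominates every feasible polynomial on $J$, and $p\ge1$ at both endpoints. The signs of $p(s_i)$ alternate, except across $J$. So $p$ has at least $d-1$ real zeros, and therefore only real zeros. Thus $\log p$ is concave on $J$, and $p\ge1$ there. ∎

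*Proof of Theorem 3.* By Markov's inequality, $\|G\|_2^2\le\|G\|_F^2\le10nb$ with probability at least $0.9$. Assume this and (3.3), which together hold with probability at least $0.89$. With $\xi=8\ell\delta$, the hypothesis on $\delta$ gives

$$
\xi^2\|G\|_2^2<\eta/\ell. \tag{3.4}
$$

Let $z\in W$ be at distance at least $\epsilon$ from $\lambda(A)$. The polynomial $P_z$ of (2.3) has $P_z(z)\ge1/2$, so $\|P_z(A)G\|_2^2/P_z(z)^2\le4\delta^2\|G\|_2^2<\eta$. The upper count, with $J=\{z\}$ and $r=0$, rules out $z$.

Now let $J=[c-h,c+h]\subset W$ be a cluster interval containing $r$ eigenvalues. These lie within $h-\epsilon$ of $c$, and $\epsilon\le h\le\ell\epsilon$. Choose one of them, $\lambda$. For an endpoint $z$ of $J$, put

$$
g(x)=\frac{P_z(x)-P_z(\lambda)}{x-\lambda}.
$$

Then $\deg g\le2t-1$ and $|g(z)|\ge(\frac12-\delta)/(2h)\ge1/(8h)$. An eigenvalue $\lambda_j\notin J$ satisfies $|\lambda_j-\lambda|>2\epsilon$, and hence $|\lambda_j-c|\le\ell|\lambda_j-\lambda|$. It also satisfies $|g(\lambda_j)|\le\delta/|\lambda_j-\lambda|$.

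We may thus apply Lemma 4, with $\omega(x)=|x-c|/h$, to the polynomials $g/g(z)$. We obtain $p$ of degree at most $2t-1$ with

$$
p\ge1\text{ on }J,\qquad|p(\lambda_j)|\le\frac{\xi h}{|\lambda_j-c|}\le\xi\quad\text{for }\lambda_j\notin J.
$$

The matrix $p(A)G$ is within $\xi\|G\|_2$ of a matrix of rank at most $r$. By (3.4), the upper count applies.

For the lower count, let $X$ hold the $r$ eigenvectors of the cluster. For $y\in\operatorname{range}(G^*X)$ put $x=p(A)Gy$. By (3.3), $\|X^*x\|_2^2\ge\eta\|y\|_2^2$, so these vectors $x$ form an $r$-dimensional space. By (3.4),

$$
\|(A-cI)x\|_2^2\le(h-\epsilon)^2\|X^*x\|_2^2+\xi^2h^2\|G\|_2^2\|y\|_2^2\le\big((h-\epsilon)^2+h^2/\ell\big)\|x\|_2^2 .
$$

Since $h^2/\ell\le\epsilon h$ and $\epsilon\le h$, the right side is at most $h^2\|x\|_2^2$. ∎

### 3.4. Real symmetric matrices

Lemma 1 depends on the unitary group. For real matrices we obtain a weaker statement, in which the multiplicities may change.

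For $q$ uniform on the real unit sphere and a real unit vector $u$, we have $\mathbb P(|u^Tq|<\delta/\sqrt n)\le\delta$. So $\mathcal S^{\mathbb R}_m=\{z:\chi_m(z)\ge\delta^2/n\}$ has level $\delta$ on real symmetric matrices.

**Theorem 4.** *Let $A$ be real symmetric of order $n\ge4t+2$, and let $z\in\mathcal S^{\mathbb R}_{4t}$. Consider a real algorithm with $t$ products that has level $\delta$ on real symmetric matrices. There is a real symmetric $B$ of order $n$, with $\lambda(B)\subset\lambda(A)$, on which $\mathbb P(z\notin\mathcal T)\le(n\delta^2)^{1/4}$.*

If $n\le4t+1$, Lanczos terminates within $4t+1$ steps in any case.

*Proof.* Let $\alpha$ be the minimum of $\max_{\lambda(A)}|p|$ over $\deg p\le2t$ and $p(z)=1$. Squaring a minimizer gives $\alpha^4\ge\chi_{4t}(z)\ge\delta^2/n$. These polynomials form an affine space of dimension $2t$. By Helly's theorem, the minimum is still $\alpha$ on some subset $S\subset\lambda(A)$ with $|S|\le2t+1$.

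Regard a Hermitian matrix of order $\lfloor n/2\rfloor$ as a real symmetric matrix of twice that order. If $n$ is odd, append the eigenvalue $\lambda_1$. The real algorithm then defines a level-$\delta$ algorithm for Hermitian matrices with $t$ products. Choose a Hermitian $H$ of order $\lfloor n/2\rfloor$ with $\lambda(H)=S$. By (2.3), on $UHU^*$ we have $\mathbb P(z\notin\mathcal T)\le\delta/\alpha\le(n\delta^2)^{1/4}$. The same bound holds for at least one value of $U$. ∎

## 4. Error bounds for singular values

Let $A\in\mathbb C^{n'\times n}$ with $n'\ge n$. An algorithm may now multiply by its input or by the adjoint, $t$ times in total. It has level $\delta$ if, for every input of this size, each singular value is missed with probability at most $\delta$. We assess it on $UAV^*$, where $U$ and $V$ are independent Haar unitaries.

Let $\chi_m$ be formed from $A^*A$, which costs $2m$ products, for example by Golub–Kahan bidiagonalization. For a random start, the set

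$$
\mathcal S^{\rm sv}_m=\{z\ge0:\chi_m(z^2)\ge\delta/n\}
$$

has level $\delta$.

**Theorem 5.** *Let $\mathcal T$ be returned on $UAV^*$ by a level-$\delta$ algorithm with $t$ products, and let $z\ge0$. For every unit starting vector,*

$$
\mathbb P(z\notin\mathcal T)\sqrt{\chi_t(z^2)}\le\delta .
$$

*If $\delta\le1/8$ and $\mathbb P(z\notin\mathcal T)\ge1/2$, then a uniformly random start gives $\mathbb P(z\in\mathcal S^{\rm sv}_{st})\le\delta$, with $s$ as in Theorem 2.*

The costs are again $2t$ and $2st$ products.

*Proof.* We claim that Lemma 1 holds for lists of *squared* singular values, with degree $t$ in place of $2t$.

For fixed $V_1$ and $V_2$ with $t$ columns in total, each real-linear functional of $(BV_1,B^*V_2)$ is $\operatorname{Re}\operatorname{tr}XB$ with $\operatorname{rank}X\le t$. Let $B=U\Sigma V^*$ and $\zeta=\operatorname{tr}XB$. Phase invariance gives $\mathbb E\,\zeta^a\bar\zeta^{a'}=0$ for $a\ne a'$. Schur's orthogonality relations state that, for $Y\in\mathbb C^{n'\times n'}$,

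$$
\mathbb E\,s_\kappa(YU)\overline{s_{\kappa'}(YU)}=\mathbf 1_{\kappa=\kappa'}\,s_\kappa(YY^*)/s_\kappa(I_{n'}).
$$

Apply them with $Y=\Sigma V^*X$, and average over $V$ by (2.1). This gives

$$
\mathbb E|\zeta|^{2a}=\sum_{|\kappa|=a}(f^\kappa)^2\,\frac{s_\kappa(XX^*)\,s_\kappa(\Sigma^*\Sigma)}{s_\kappa(I_{n'})\,s_\kappa(I_n)},
$$

where $\kappa$ has at most $n$ parts. Only partitions with at most $t$ parts contribute. Step 1 of Lemma 1 therefore goes through with degree $t$.

Steps 2 and 3 apply unchanged when the pattern of products with $B$ and $B^*$ is fixed. In general, for each of the $2^t$ patterns, force the algorithm to follow that pattern and output 0 if it would have deviated. The original output is the sum of these outputs. This proves the claim, and the first assertion follows as in Theorem 1.

The input has the same distribution as $QH$, where $Q$ is a Haar isometry and $H=V(\Sigma^*\Sigma)^{1/2}V^*$ is independent of $Q$. Once $Q$ is revealed, each product costs one product with $H$. So Lemma 2 remains valid. The proofs of Lemma 3 and Theorem 2 now apply with squared singular values as nodes, and the final polynomial has degree at most $st$. ∎

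## 5. Examples

**The factor 2 is sharp.** Let $A$ have exactly $2t$ distinct eigenvalues, and let $\psi$ be its minimal polynomial. On input $B$, draw a uniformly random $q$ and compute $Bq,\dots,B^tq$. These vectors determine $q^*\psi(B)q$. Return $\lambda(A)$ if this number is zero, and $\mathbb R$ otherwise.

If $B$ has an eigenvalue outside $\lambda(A)$, then $\psi(B)\ne0$, and the number is almost surely nonzero. The algorithm thus has level 0. On $UAU^*$ it rules out every $z\notin\lambda(A)$ with $t$ products.

On the other hand, no nonzero polynomial of degree at most $2t-1$ vanishes on $\lambda(A)$. So $\chi_{2t-1}(z)>0$ almost surely, and $\mathbb P(z\in\mathcal S_{2t-1})\to1$ as $\delta\to0$. Theorem 1 is therefore false with $2t-1$ steps.

If $A$ has more than $2t$ distinct eigenvalues, (2.3) shows that a level-0 algorithm with $t$ products rules out no given point with positive probability. A positive failure probability is then unavoidable.

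**Quadratic accuracy is the limit.** Let $\lambda_1=1+\gamma$ with $\gamma>0$. Let the other eigenvalues lie in $[-1,1]$ and include the $2t$ extreme points of the Chebyshev polynomial $C_{2t-1}$.

Take $z=\lambda_1+\epsilon$ in (2.3). The polynomial $(P(x)-P(\lambda_1))/(x-\lambda_1)$ has degree at most $2t-1$ and modulus at most $\delta/\gamma$ at those points. Lagrange interpolation gives

$$
\mathbb P(z\notin\mathcal T)\le\delta\Big(1+\frac\epsilon\gamma\,C_{2t-1}(1+\gamma+\epsilon)\Big).
$$

So for $\delta\le1/4$, certifying $\lambda_1$ to accuracy $\epsilon$ with probability $1/2$ requires

$$
\epsilon\,C_{2t-1}(1+\gamma+\epsilon)\ge\frac{\gamma}{4\delta}.
$$

The classical bound on the Ritz value error after $t$ Lanczos steps decays like $C_{t-1}(1+\gamma)^{-2}$ [18]. This is the rate of the squared residual in (1.2), and it is the same exponential rate as in the lower bound. No other subspace or extraction, including Nyström-type and sketched ones, can certify a faster rate on these matrices.

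## 6. Discussion and future directions

For a Hermitian matrix accessed through products, the error bounds that can be guaranteed are governed by one computable function, the Christoffel function (1.3). Blocking, restarting and sketching may save memory, communication or arithmetic. At high confidence levels they cannot save more than half of the products needed to rule out a point of the real line, on any spectrum.

Three questions remain open.

1. We do not know whether the factor $\log t$ in Theorem 2 is needed for constant $\delta$.
2. For real symmetric matrices we have not proved optimality with the multiplicities fixed. The orthogonal analogue of Step 1 requires deleting two copies of an eigenvalue, so simple real spectra appear to need another idea.
3. The cost in Theorem 3 grows with the cluster size, while our lower bound does not. A matching bound for large clusters would have to account for the cost of counting.

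Our model also excludes rounding errors, and preconditioners that carry information about the eigenvectors. It would be useful to know which forms of Lemma 1 survive in those settings.
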